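\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sE}{\mathsf E}
\newcommand{\sn}{\mathsf n}
\newcommand{\ep}{\varepsilon}
\newcommand{\Lim}{\operatorname{Lim}}
\newcommand{\step}[1]{\smallskip\noindent\textsc{Step}\,#1.}

\begin{document}
\title[SOS surfaces above a wall in all dimensions]{Limit Shape and Boundary Layer for SOS Surfaces above a Wall in All Dimensions}
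\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the macroscopic shape of the low temperature $(d+1)$-dimensional Solid-On-Solid surface above a hard wall, for every $d\ge2$ and every bounded Lipschitz domain. The surface is terraced. Its level sets minimize an anisotropic perimeter minus a volume term, whose coefficient grows geometrically from the top level down. For $d\ge3$ we also prove that the height at distance $r$ from a side of a box of size $L$ is of order $\sqrt r$, until it comes within $O(\log\log L)$ of its bulk value. The level surfaces thus pile up on the scale $(\log L)^2$, which replaces the planar scale $L^{1/3}$.
\end{abstract}
\maketitle

\section{Introduction, Notation and Results}

\subsection{Level sets of SOS surfaces and geometric tilts}
A hard wall lifts the low temperature SOS surface over a region of linear size $L$ to a height of order $\log L$ \cite{BEF}. Over a square in $\Z^2$ the macroscopic picture was found by Caputo, Lubetzky, Martinelli, Sly and Toninelli \cite{CLMST}. The level lines are nested, and each is pushed outwards by a pressure which is $e^{4\beta}$ times that on the line above it. Each line has the shape of the Ising droplet of \cite{SS}, and along the sides of the square the lines are stacked in a thin layer. Caputo, Ioffe and Wachtel \cite{CIW1,CIW2} modelled this stack by Brownian paths under geometric area tilts, see also \cite{DLZ,CG,BCG}. The width $L^{1/3}$ of the layer has now been established in the SOS model itself \cite{CKL,CHKS}. The limit shape of the Discrete Gaussian surface over a square was obtained in \cite{CL}.

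All of this work is planar. It treats level lines as perturbed random walks, and it uses the fact that a curve of constant anisotropic curvature is an arc of the Wulff shape. Neither tool exists for $d\ge3$. As far as we know, the limit shape was not known for $d\geq3$ or for general planar domains, and the scale of the stack was not known for $d\ge3$.

We prove that the picture of nested level sets under geometric pressures is correct in all dimensions and all Lipschitz domains, and we find the scale of the stack for $d\ge3$. The main obstacle is that there are order $\log L$ level surfaces, which interact with one another and with the boundary through potentials of no definite sign, see \cite{IST,CHKS}. We never estimate these potentials at short range. Instead we compare the surface with a second copy through the four functions theorem \cite{AD} and its midpoint version \cite{KL,HKS}.

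Several ingredients are borrowed. Our estimates for a single level surface adapt the $L^1$ approach to the Wulff construction \cite{Bo,CP,BIV} and Dobrushin's proof of rigidity \cite{Do}. For $d=2$, the bound of a staircase partition function by a product over its steps appears in \cite{CMT}. The counting of zeros in Lemma~\ref{lem:zeros} goes back to \cite{Ch,CV}. Lemma~\ref{lem:gain} is a quantitative form of strict convexity of the surface tension, proved qualitatively in \cite{Sh}, and it uses the level set decomposition of discrete convex analysis \cite{Mu}. Stacks of rigid surfaces with a prescribed spacing and no wall were recently studied in \cite{AGP}.

\subsection{Organization of the paper}
The model, the variational problem and the results are in Subsections~\ref{sub:model}--\ref{sub:results}. Section~\ref{sec:tools} collects the inequalities and the low temperature estimates. The limit shape is derived in Section~\ref{sec:shape} and the boundary layer in Section~\ref{sec:layer}. These two sections are independent of each other. Open problems are listed in Subsection~\ref{sub:open}.

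\subsection{SOS measures}\label{sub:model}
Throughout, $d\ge2$, the inverse temperature $\beta\ge\beta_0(d)$ is large and fixed, and
\[
\lambda=e^{2d\beta}.
\]
Distances are in the sup norm. Positive constants $c,C$ may depend on $d$, $\beta$ and the macroscopic sets in play, while $C_0$ depends only on $d$. For a finite $V\subset\Z^d$, let $\partial V$ be its outer vertex boundary and $\sE(V)$ the set of edges which meet $V$. For a boundary condition $\xi$ and a set $\cA$ of functions $\phi:\Z^d\to\Z$ equal to $\xi$ off $V$, put
\[
Z_V^\xi(\cA)=\sum_{\phi\in\cA}e^{-\beta\cH_V(\phi)},\qquad \cH_V(\phi)=\sum_{e\in\sE(V)}|\nabla_e\phi| .
\]
The total mass is $Z_V^\xi$ and the normalized measure is $\mu_V^\xi$. We write $\cH$ for the sum over all edges. The surface above a wall is
\[
\pi_V^\xi=\mu_V^\xi(\,\cdot\mid\phi\ge0\text{ on }V),\qquad \pi_V=\pi_V^0 .
\]
Along boxes, $\mu_V^0$ converges to a translation invariant measure $\mu$ \cite{BW}. The effect of the wall is governed by the constant
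\[
\kappa=\lim_{n\to\infty}\lambda^n\mu(\phi_0=-n)\in(0,2],
\]
see Lemma~\ref{lem:spikes}. Finally, $(\theta_x\phi)_z=\phi_{x+z}$.

\subsection{The variational problem}\label{sub:var}
Let $\tau(\sn)$ be the free energy per unit area of a step of height one with unit normal $\sn$. It is defined in \eqref{eq:tau}, and we show in Subsection~\ref{sub:lower} that it extends to a norm on $\R^d$. For a set $E$ of finite perimeter, with reduced boundary $\partial^*E$ and outer normal $\sn_E$ \cite{AFP}, put
\[
\cP(E;O)=\int_{\partial^*E\cap O}\tau(\sn_E),\qquad \cP(E)=\cP(E;\R^d),\qquad \cF_p(E)=\cP(E)-p|E| .
\]
Fix a bounded open set $\Omega\subset\R^d$ with Lipschitz boundary. By compactness and lower semicontinuity, $\cF_p$ has minimizers among subsets of $\Omega$. Submodularity of the perimeter gives
\[
\cF_p(E\cap E')+\cF_{p'}(E\cup E')\le\cF_p(E)+\cF_{p'}(E')-(p'-p)|E\setminus E'| .
\]
Hence there are a smallest and a largest minimizer $E^-(p)\subset E^+(p)$, and $E^+(p)\subset E^-(p')$ for $p<p'$. In particular the minimizer is unique for all but countably many $p$. It is empty when $p$ is below the Cheeger constant
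\[
p_c(\Omega)=\inf_{E\subset\Omega}\cP(E)/|E|>0,
\]
and $|\Omega\setminus E^-(p)|\le\cP(\Omega)/p$. Given $a>0$, define the pressures and the terraced profiles
\[
p_k=a\kappa\lambda^{-k}\quad(k\in\Z),\qquad u^\pm(y)=\max\{k:\ y\in E^\pm(p_k)\}.
\]
The functions $u^\pm$ are bounded above and finite a.e.\ in $\Omega$. They coincide for all but countably many $a$.

\subsection{Limit shape and boundary layer}\label{sub:results}
Put $\Lambda_L=L\Omega\cap\Z^d$. For a closed box $\Delta\subset\R^d$ and a bounded local function $f$, write $F=(\Delta,f)$ and
\[
\langle F,\phi\rangle_L=L^{-d}\sum_{x\in L\Delta\cap\Z^d}f(\theta_x\phi),\qquad
\langle F,u\rangle=\int_\Delta\mu\big(f(\,\cdot+u(y))\big)\,dy .
\]

\begin{theorem}\label{thm:shape}
Let $d\ge2$. Let $L\to\infty$ along a sequence, and let $h_L$ be integers with $L\lambda^{-h_L}\to a\in(0,\infty)$. For every $\delta>0$ and every $F=(\Delta,f)$ with $\Delta\subset\Omega$ and $f$ increasing,
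\[
\pi_{\Lambda_L}\Big(\langle F,u^-\rangle-\delta\le\langle F,\phi-h_L\rangle_L\le\langle F,u^+\rangle+\delta\Big)\longrightarrow1 .
\]
In particular, for all but countably many $a$, the averages $\langle F,\phi-h_L\rangle_L$ converge in probability to $\langle F,u^+\rangle$ for every bounded local $f$.
\end{theorem}

With $h_L=\lfloor\frac1{2d\beta}\log L\rfloor$, every sequence of sizes has a subsequence to which the theorem applies. When $u^-=u^+$, it says that near $Ly$ the surface is in the pure phase of height $h_L+u^+(y)$. Taking for $f$ the indicator that the median over a large box is at least $k$, we see that the smoothed level set $\{\phi\ge h_L+k\}$ is close in volume to $LE^+(p_k)$. Layer number $h$ appears when $\kappa L\lambda^{-h}$ crosses $p_c(\Omega)$. It appears with a macroscopic volume, since $E^-(p)$ contains the largest Cheeger set $E^+(p_c)$ for all $p>p_c$. For the planar square, \cite{CLMST} proves convergence in the stronger Hausdorff sense.

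The next result describes the surface near a flat side. Write $x=(y,t)\in\Z^{d-1}\times\Z$.

\begin{theorem}\label{thm:layer}
Let $d\ge3$. There are $c,C>0$, depending only on $d$ and $\beta$, such that the following holds for all finite $V$ and all integers $r\ge1$.
\begin{enumerate}
\item If $V\subset\{t\ge1\}$ and $x=(y,t)$ with $t\le r$, then
\begin{equation}\label{eq:up}
\pi_V\big(\phi_x\ge C\sqrt r\big)\le e^{-\sqrt r}.
\end{equation}
\item If $V\supset[-L,L]^{d-1}\times[1,L]$ and $x=(0,r)$ with $r\le L/2$, then for all $j\ge0$
\begin{equation}\label{eq:low}
\pi_V(\phi_x\le j)\le C\lambda^j\Big(e^{-c\sqrt r}+\frac{\log L}{L}\Big).
\end{equation}
\end{enumerate}
\end{theorem}

For instance, let $V=[-L,L]^{d-1}\times[1,2L+1]$, and let $X_j=\inf\{t\ge1:\phi_{(0,t)}\ge j\}$ be the distance of the $j$-th level surface from the centre of a side. A union bound in \eqref{eq:up}, and \eqref{eq:low} with $r$ a large multiple of $j^2$, give
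\[
\pi_V\big(cj^2\le X_j\le Cj^2\big)\ge1-Ce^{-cj}-C\lambda^j\,\frac{\log L}{L},\qquad j\ge1 .
\]
So $X_j$ is of order $j^2$ up to $j=h_L-O(\log\log L)$, where it is of order $(\log L)^2$. In the plane the corresponding scales are $\lambda^{j/3}$ and $L^{1/3}$ \cite{CHKS}. For the last $O(\log\log L)$ surfaces we obtain only the lower bound $X_j\ge c(\log L)^2$.

\section{Inequalities and low temperature estimates}\label{sec:tools}

\subsection{Four functions and stochastic domination}
The following is \cite[Theorems 1.1 and 1.2]{HKS}, due originally to \cite{AD} and \cite{KL}.

\begin{lemma}\label{lem:four}
Let $(T_-,T_+)$ be either $(\phi\wedge\psi,\phi\vee\psi)$ or $(\lfloor\frac{\phi+\psi}2\rfloor,\lceil\frac{\phi+\psi}2\rceil)$. If $f_1,\dots,f_4:\Z^V\to[0,\infty)$ satisfy $f_1(\phi)f_2(\psi)\le f_3(T_-)f_4(T_+)$ for all $\phi,\psi$, then $\sum f_1\sum f_2\le\sum f_3\sum f_4$.
\end{lemma}

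In both cases $|\nabla_eT_-|+|\nabla_eT_+|\le|\nabla_e\phi|+|\nabla_e\psi|$ on every edge. With $\cA\wedge\cB=\{\phi\wedge\psi:\phi\in\cA,\psi\in\cB\}$, and $\cA\vee\cB$ defined likewise, we get
\begin{equation}\label{eq:AD}
Z_V^\xi(\cA)\,Z_V^{\xi'}(\cB)\le Z_V^{\xi\wedge\xi'}(\cA\wedge\cB)\,Z_V^{\xi\vee\xi'}(\cA\vee\cB).
\end{equation}
This contains the usual monotonicity. The measure $\mu_V^\xi(\cdot\mid\phi\ge0\text{ on }A)$ is stochastically increasing in $\xi$ and in $A$. Pinning sites to zero lowers $\pi_V^\xi$, so $\pi_V$ is increasing in $V$. We also use the trivial bound, for events which depend on the heights in $V$,
\begin{equation}\label{eq:bc}
\pi_V^\xi(\cA)\le\exp\Big(4d\beta\sum_{x\in\partial V}|\xi_x-\xi'_x|\Big)\,\pi_V^{\xi'}(\cA).
\end{equation}

\begin{lemma}\label{lem:zeros}
For $x\in V$ we have $\pi_V(\phi_x=j)\le\lambda^j\pi_V(\phi_x=0)$ and $\pi_V(\phi_x=0)\le C/\operatorname{dist}(x,V^c)$.
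\end{lemma}
\begin{proof}
Moving one height by one changes the weight by a factor of at most $\lambda$, which gives the first bound. Let $Q$ be a cube of side $R$. For $\phi\ge0$ and a set $A$ of zeros of $\phi$ in $Q$, the map $(\phi,A)\mapsto\phi+\1_{Q\setminus A}$ is injective, and it raises the energy by at most $2dR^{d-1}+2d|A|$. So the number $N$ of zeros satisfies $\pi_Q((1+1/\lambda)^N)\le e^{2d\beta R^{d-1}}$. By Jensen's inequality some $z\in Q$ has $\pi_Q(\phi_z=0)\le C/R$. Take $R=\operatorname{dist}(x,V^c)$, translate $Q$ so that $z=x$, and use monotonicity in the domain.
\end{proof}

\subsection{Polymers}
Two edges \emph{touch} if their midpoints are at distance at most $1$. Connectivity of edge sets refers to this relation, and $\bar S$ is the set of edges which touch $S$. For $g:\Z^d\to\Z$ let $S(g)=\{e:\nabla_eg\ne0\}$. The four edges of a plaquette touch one another. Therefore the restriction of $\nabla g$ to a component of $S(g)$ is curl free, and if the component is finite it is the gradient of a finitely supported function.

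A \emph{polymer} is a finitely supported $\gamma\not\equiv0$ with $S(\gamma)$ connected. Its support has diameter at most $C_0\cH(\gamma)$, and $\sum_x|\gamma_x|\le C_0\cH(\gamma)^2$. Every finitely supported function is uniquely a sum of polymers which do not touch. We write $g\sqsubset\phi$ if $g$ is the sum of some of the polymers of $\phi$.

At most $C_0^m$ integer labellings of edges have $\ell^1$ norm $m$ and a connected support through a given edge. Consequently, for labellings $\omega$ of a given set of $N$ edges,
\begin{equation}\label{eq:entropy}
\sum_{\omega:\ \operatorname{supp}\omega\text{ has at most }m\text{ components}}e^{-\beta\|\omega\|_1/4}\le(1+N)^m .
\end{equation}

For a finite edge set $\sE$, let $\nu_\sE$ be the probability measure with weights $e^{-\beta\cH(\phi)}$ on finitely supported $\phi$ with $S(\phi)\subset\sE$. This is a hard core gas of polymers, and $\nu_{\sE(V)}=\mu_V^0$ if $V$ is a box. As for any such gas, $\nu_\sE(g\sqsubset\phi)\le e^{-\beta\cH(g)}$, and so for $t_\gamma\ge0$
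\begin{equation}\label{eq:peierls}
\nu_\sE\Big(\prod_{\gamma\sqsubset\phi}(1+t_\gamma)\Big)\le\exp\Big(\sum_\gamma t_\gamma e^{-\beta\cH(\gamma)}\Big).
\end{equation}
By the cluster expansion \cite{KP}, the logarithm of the partition function is $\sum_{X\subset\sE}\Phi(X)$. The sum is over connected edge sets, $\Phi$ is invariant under the lattice symmetries, and $|\Phi(X)|\le e^{-\beta|X|/2}$. The law of finitely many heights under $\nu_\sE$ tends in total variation to their law under $\mu$ as their distance from $\sE^c$ grows, uniformly in $\sE$. Also $\mu(\phi_0=0)\ge0.9$. If $S(g)\subset\sE$, then
\begin{equation}\label{eq:rho}
\nu_\sE(g\sqsubset\phi)=e^{-\beta\cH(g)-W_\sE(S(g))},\qquad W_\sE(S)=\sum_{X\subset\sE,\ X\cap\bar S\ne\emptyset}\Phi(X),
\end{equation}
and given this event $\phi-g$ has law $\nu_{\sE\setminus\overline{S(g)}}$. We write $W$ when $\sE$ consists of all edges. For sets $S_i$ at mutual distance at least $\rho$,
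\begin{equation}\label{eq:W}
|W_\sE(S)-W_\sE(S')|\le|S\triangle S'|,\qquad\Big|W_\sE\Big(\bigcup_iS_i\Big)-\sum_iW_\sE(S_i)\Big|\le Ce^{-\rho}\sum_i|S_i\cap\bar\sE| .
\end{equation}
Likewise $|W_\sE(S)-W(S)|\le Ce^{-\rho}|S|$ if $S$ is at distance $\rho$ from $\sE^c$.

\begin{lemma}\label{lem:spikes}
Put $q_n=\lambda^n\nu_\sE(\phi_x=-n)$ for $n\ge0$. Then $q_n\le2$. The limit $\kappa$ exists, and $\sup_nq_n\le\kappa+o(1)$ as $\operatorname{dist}(x,\sE^c)\to\infty$. The nearest neighbour cluster of $x$ in $\{\phi>0\}$ has diameter at least $s\ge1$ with probability at most $e^{-s}$.
\end{lemma}
\begin{proof}
For $n\ge1$, let $A$ be the cluster of $x$ in $\{\phi\le-n\}$ with its holes filled. If $A\neq\emptyset$, then $A$ and $A^c$ are connected, so $\1_A$ is a polymer. Adding $\1_A$ to $\phi$ lowers the energy by $\cH(\1_A)$. With $n=1$ and the symmetry $\phi\mapsto-\phi$, this proves the last claim.

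Let $D_n$ be the event that the cluster has at least two sites. Then $\cH(\1_A)\ge4d-2>2d$, and the sum of $e^{-\beta\cH(\1_A)}$ over such sets $A\ni x$ is at most $1/(2\lambda)$. The map sends $D_n$ into $D_{n-1}$, so $\nu_\sE(D_n)\le(2\lambda)^{-n}$. On $\{\phi_x=-n\}\setminus D_n$, raising $\phi_x$ by one multiplies the weight by $\lambda$. Hence $q_n\le q_{n-1}+2^{-n}$, and $q_n\le q_N+2^{-N}$ for $n\ge N$. The same holds for $\mu$, for which the sequence is also nondecreasing, because lowering one height by one costs at most a factor $\lambda$. The claims follow from the local convergence of $\nu_\sE$ to $\mu$.
\end{proof}

\subsection{The step free energy}
For a unit vector $\sn$, let $i$ be the first index with $|\sn_i|=\|\sn\|_\infty$. Let $Q(\sn)$ be the box with side $[-d,d]$ in direction $i$ and sides $[-\frac12,\frac12]$ in the other directions. It cuts the area $\alpha(\sn)=1/\|\sn\|_\infty$ out of $\sn^\perp$. Put $\chi_\sn(x)=\1\{x\cdot\sn<0\}$ and $Q_s=sQ(\sn)\cap\Z^d$ for $s\in\mathbb N$. Let $\cG_s(\sn)$ be the set of $g:\Z^d\to\Z$ which equal $\chi_\sn$ off $Q_s$ and for which no component of $S(g)$ lies inside $\sE(Q_s)$. Define
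\begin{equation}\label{eq:tau}
\begin{gathered}
w(g)=e^{-\beta\cH_{Q_s}(g)-W(S(g)\cap\sE(Q_s))},\qquad \Xi_s(\sn)=\sum_{g\in\cG_s(\sn)}w(g),\\
\tau(\sn)=\liminf_{s\to\infty}\frac{-\log\Xi_s(\sn)}{\alpha(\sn)s^{d-1}} .
\end{gathered}
\end{equation}
Reflection gives $\tau(-\sn)=\tau(\sn)$, and the term $g=\chi_\sn$ gives $\tau\le C$. Every $g\in\cG_s(\sn)$ jumps on each line through $Q_s$ in direction $i$. Also $S(g)\cap\sE(Q_s)$ has $O(s^{d-2})$ components, since each of them touches $S(\chi_\sn)\setminus\sE(Q_s)$. So \eqref{eq:entropy} and \eqref{eq:W} give $\tau\ge c$.

\section{The limit shape}\label{sec:shape}

\subsection{Profiles and the main estimate}
Let $O$ be the interior of a finite union of closed cubes of a grid in $\R^d$. Put $V_L=LO\cap\Z^d$ and $\mu_L=\mu^0_{V_L}$. Enumerate as $F_1,F_2,\dots$ the pairs $(\Delta,f)$ in which $\Delta\subset O$ has rational corners and $f$ is the indicator that finitely many heights take prescribed values. Set
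\[
\varrho_L(\phi,u)=\sum_j2^{-j}\big|\langle F_j,\phi\rangle_L-\langle F_j,u\rangle\big| .
\]
Here and below $u$ is an integer valued function of bounded variation on $\R^d$ which vanishes off $O$. A sequence $\phi^L$ \emph{has profile} $u$ if $\varrho_L(\phi^L,u)\to0$. By Scheff\'e's lemma, $\langle F,\phi^L\rangle_L\to\langle F,u\rangle$ then holds for all $\Delta\subset O$ and all bounded local $f$. For events $\cA_L$, let $\Lim\cA_L$ be the set of profiles of subsequences $\phi^L\in\cA_L$.

On $\{u=i\}$ the sites with $\phi^L_x=i$ have limiting density at least $0.9$, and elsewhere at most $0.1$. So the profile is unique. Suppose that $\phi^L$ and $\psi^L$ have profiles $u$ and $v$. On $\{u=i,v=j\}$ the sites where $\phi^L\wedge\psi^L=i\wedge j$ have density at least $0.8$. Hence
\begin{equation}\label{eq:minmax}
\text{any profile of $\phi^L\wedge\psi^L$ equals $u\wedge v$, and likewise for $\vee$.}
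\end{equation}

Let $h=h(L)$ satisfy $L\lambda^{-h}\to b\in(0,\infty)$, and put $U(j)=b\kappa\lambda^{-j}/(\lambda-1)$. If $u_+$ has compact support in $O$, define
\begin{equation}\label{eq:J}
J(u)=\sum_{j\ge1}\cP(\{u\ge j\})+\int_OU(u_+)=U(0)|O|+\sum_{j\ge1}\cF_{b\kappa\lambda^{-j}}(\{u\ge j\}).
\end{equation}

\begin{proposition}\label{prop:LD}
\emph{(a)} Let $\cA_L\subset\{\phi\ge-h\}$, and suppose that $u_+$ has compact support in $O$ for all $u\in\Lim\cA_L$. Then
\[
\limsup L^{1-d}\log\mu_L(\cA_L)\le-\inf\{J(u):u\in\Lim\cA_L\}.
\]
\emph{(b)} Let $v\ge0$ be bounded, with compact support in $O$. There are events $\cB_L\subset\{\phi\ge-h\}$ such that every sequence $\psi^L\in\cB_L$ has profile $v$, and $\liminf L^{1-d}\log\mu_L(\cB_L)\ge-J(v)$.
\end{proposition}

The proposition assigns no cost to steps along $\partial O$. This is why we never need to know whether the boundary attracts them.

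\subsection{Proof of Theorem~\ref{thm:shape}}
Assume $0\le f\le1$. By compactness and lower semicontinuity, for all $p,\delta'>0$ there is $c>0$ such that every $E\subset\Omega$ satisfies
\begin{equation}\label{eq:stab}
|E\setminus E^+(p)|+|E^-(p)\setminus E|\ge\delta'\quad\Longrightarrow\quad\cF_p(E)\ge\min_{E'\subset\Omega}\cF_p(E')+c .
\end{equation}
Choose $K_0$ with $|\Omega\cap\{u^-\le-K_0\}|\le\delta/2$. For $K\ge K_0$ we use Proposition~\ref{prop:LD} with $h=h_L-K$, after adding $h$ to all configurations. Thus the boundary condition is $h$, the wall is at $0$, and profiles are measured from the level $h$. The level $j=K+k$ in \eqref{eq:J} carries the pressure $p_k$.

\step{1} \emph{Upper bound.} Let $O$ be a cube containing $\bar\Omega$. Let $v=(u^++K)_+$ on $\Omega$ and $v=0$ elsewhere, and take $\cB_L$ from part (b). Let $\cA_L$ be the set of $\phi\ge0$ which vanish off $\Lambda_L$ and satisfy $\langle F,\phi-h_L\rangle_L>\langle F,u^+\rangle+\delta$.

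If $\phi\in\cA_L$ and $\psi\in\cB_L$, then $\phi\wedge\psi$ is nonnegative and vanishes off $\Lambda_L$. So \eqref{eq:AD} gives
\begin{equation}\label{eq:compare}
\pi_{\Lambda_L}(\cA_L)\le\frac{\mu^h_{V_L}(\cA_L\vee\cB_L)}{\mu^h_{V_L}(\cB_L)} .
\end{equation}
All the level surfaces below $h$ have dropped out of this bound.

Let $u\in\Lim(\cA_L\vee\cB_L)$. Since $\phi\vee\psi=\psi$ off $\Lambda_L$, we have $u=0$ off $\Omega$. Since $f$ is increasing, $\langle F,u-K\rangle\ge\langle F,u^+\rangle+\delta$, so $u-K>u^+$ on a subset of $\Omega$ of volume at least $\delta$. Hence, for one of finitely many levels $k>-K_0$, the set $\{u\ge K+k\}\setminus E^+(p_k)$ has volume at least some $\delta'>0$ independent of $u$. Every level set of $v$ is a minimizer, so \eqref{eq:J} and \eqref{eq:stab} give $J(u)\ge J(v)+c$. By Proposition~\ref{prop:LD}, the right side of \eqref{eq:compare} tends to zero.

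\step{2} \emph{Lower bound with a raised boundary.} Now let $\cA_L$ be the decreasing event $\langle F,\phi-h_L\rangle_L<\langle F,u^-\rangle-\delta$. If a profile $u$ satisfies $\langle F,u-K\rangle\le\langle F,u^-\rangle-\delta$, then
\begin{equation}\label{eq:deficit}
|E^-(p_k)\setminus\{u\ge K+k\}|\ge\delta'
\end{equation}
for one of the finitely many $k>-K_0$ with $E^-(p_k)\ne\emptyset$. Here $\delta'$ does not depend on $K$. Let $c_*$ be a constant in \eqref{eq:stab} which works for all these levels.

Since $\Omega$ is Lipschitz, the flow of a suitable smooth vector field moves $\bar\Omega$ into $\Omega$, and it changes $\cF_p$ continuously. So there is an open $D\Subset\Omega$ such that, for the same levels, the minimum of $\cF_{p_k}$ over subsets of $D$ is within $c_*/2$ of the minimum over subsets of $\Omega$. Choose $O$ with $\bar D\cup\Delta\subset O\Subset\Omega$. Neither $D$ nor $O$ depends on $K$. Let $v\geq0$ be such that $\{v\ge K+k\}$ minimizes $\cF_{p_k}$ over subsets of $D$ for every $k>-K$. These sets are nested, as in Subsection~\ref{sub:var}. Take $\cB_L$ from part (b), and regard $\cA_L$ as a set of nonnegative configurations equal to $h$ off $V_L$. By \eqref{eq:AD},
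\[
\pi^h_{V_L}(\cA_L)\le\frac{\mu^h_{V_L}(\cA_L\wedge\cB_L)}{\mu^h_{V_L}(\cB_L)} .
\]
Any $u\in\Lim(\cA_L\wedge\cB_L)$ satisfies \eqref{eq:deficit} and $u\le v$. Its positive level sets lie in $D$. Thus all the terms of $J(u)-J(v)$ in \eqref{eq:J} are nonnegative, and one of them is at least $c_*/2$. For large $L$ we obtain
\begin{equation}\label{eq:raised}
\pi^h_{V_L}(\cA_L)\le e^{-c_*L^{d-1}/3}.
\end{equation}

\step{3} \emph{Return to zero boundary conditions.} Condition $\pi_{\Lambda_L}$ on the heights off $V_L$, and put $Y=\sum_{x\in\partial V_L}(h-\phi_x)_+$. Lower the boundary condition to $\phi\wedge h$, and use \eqref{eq:bc} and \eqref{eq:raised}. The conditional probability of $\cA_L$ is then at most $\exp(4d\beta Y-c_*L^{d-1}/3)$. By Lemma~\ref{lem:zeros}, the mean of $Y$ is at most $C\lambda^{-K}L^{d-1}$, with $C$ independent of $K$. Markov's inequality gives $\limsup\pi_{\Lambda_L}(\cA_L)\le C\lambda^{-K}/c_*$, and we let $K\to\infty$.

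The last assertion of the theorem follows because indicators of prescribed values are linear combinations of bounded increasing local functions. \qed

\subsection{Scheme of proof of Proposition~\ref{prop:LD}}
Define
\[
\cI(u)=-\lim_{\delta\downarrow0}\limsup_{L\to\infty}L^{1-d}\log\mu_L\big(\varrho_L(\phi,u)<\delta\big),
\]
and define $\cI^+(u)$ in the same way with the condition $\phi\ge-h$ added to the event. These functionals are nonnegative and lower semicontinuous in $L^1$. For a given $u$, the limit in $\delta$ may be replaced by a sufficiently slowly vanishing sequence $\delta_L$. There are four steps.

\step{1} The profile is carried by the large polymers.

\step{2} A lower bound on $\cI$ for a single level set.

\step{3} Part (b), and the convexity of $\tau$.

\step{4} Separation of the levels, and the cost of the wall.

\subsection{The skeleton}
Call a polymer \emph{small} if $\cH(\gamma)\le\log^2L$ and \emph{large} otherwise. The \emph{skeleton} $G$ of $\phi$ is the sum of its large polymers, and $G_L(y)=G(\lfloor Ly\rfloor)$. Uniformly in $\sE\subset\sE(V_L)$, the gas $\nu_\sE$ has no large polymer with probability $1-o(1)$. Let $\nu'_\sE$ be the gas conditioned on this event. It also satisfies \eqref{eq:peierls}.

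Each component of $V_L^c$ has diameter at least $cL$, so small polymers with $S(\gamma)\subset\sE(V_L)$ vanish off $V_L$. Hence $\mu_L=\nu_{\sE(V_L)}(\cdot\mid\phi=0\text{ off }V_L)\le2\nu_{\sE(V_L)}$. Under $\mu_L$ and given $G$, the field $\phi-G$ has law $\nu'_{\sE(V_L)\setminus\overline{S(G)}}$.

\begin{lemma}\label{lem:skeleton}
For every $M$ there is $\delta_L\to0$ such that, for large $L$, the event
\[
\cT_L=\{\cH(G)\le ML^{d-1},\ \varrho_L(\phi,G_L)\le\delta_L\}
\]
has $\mu_L$-probability at least $1-e^{-ML^{d-1}}$.
\end{lemma}
\begin{proof}
By \eqref{eq:peierls}, $\mu_L(e^{\beta\cH(G)/2})\le3$, which handles the first condition. Fix such a $G$, a pair $F$ and $\delta>0$. It suffices to show that $|\langle F,\phi\rangle_L-\langle F,G_L\rangle|>\delta$ has conditional probability at most $e^{-cL^d/\log^2L}$.

Cut $\Z^d$ into cubes of side $R$. Reveal the small polymers for which $S(\gamma)$ comes within distance $2$ of the boundary of a cube, and let $\Sigma$ be the sum of $\cH(\gamma)^2$ over them. By \eqref{eq:peierls}, the mean of $\exp(\Sigma/\log^2L)$ is at most $\exp(CL^d/(R\log^2L))$. So we may assume $\Sigma\le L^d/\sqrt R$. The remaining polymers form independent gases in the cubes.

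Call $x$ good if all revealed polymers vanish at $x$, and if $x$ is at distance at least $\rho$ from their edges, from $S(G)$, from $V_L^c$ and from the boundaries of the cubes. The fraction of the other sites is at most $C\rho^d/\sqrt R+o(1)$. At a good site the conditional mean of $f(\theta_x\phi)$ is within $\delta/C$ of $\mu(f(\cdot+G_x))$, if $\rho$ and $L$ are large. Choose $\rho$, then $R$, and apply Hoeffding's inequality to the sums over the good sites of the cubes.
\end{proof}

On $\cT_L$ the functions $G_L$ range over a compact subset of $L^1$, by the compactness theorem in $BV$. If $G_L\to u$ along a subsequence, then $\phi^L$ has profile $u$. It follows that for arbitrary events
\begin{equation}\label{eq:cover}
\limsup L^{1-d}\log\mu_L(\cA_L)\le-\inf\{\cI(u):u\in\Lim\cA_L\}.
\end{equation}
Indeed, the limit points of $G_L$ on $\cA_L\cap\cT_L$ form a compact subset of $\Lim\cA_L$. So for any radii $\delta_u>0$ and large $L$, the event $\cA_L\cap\cT_L$ is covered by a fixed finite family of events $\{\varrho_L(\phi,u)<\delta_u\}$ with $u\in\Lim\cA_L$. Then let $M\to\infty$. If $\cA_L\subset\{\phi\ge-h\}$, then \eqref{eq:cover} holds with $\cI^+$ in place of $\cI$.

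\subsection{A single level set}
\begin{lemma}\label{lem:single}
If $E\subset O$ has finite perimeter and $\tau(\sn_E)$ is measurable, then $\cI(\1_E)\ge\cP(E;O)$.
\end{lemma}
The measurability is obvious for polyhedra. It will hold for all $E$ once $\tau$ is known to be convex.

\begin{proof}
Fix $\ep>0$. We use De Giorgi's structure theorem and the Vitali covering theorem \cite{AFP}, as in \cite{Bo}. They give finitely many disjoint closed boxes $y_i+r_iQ(\sn_i)\subset O$ with
\[
\sum_i\tau(\sn_i)\alpha(\sn_i)r_i^{d-1}\ge\cP(E;O)-\ep,\qquad\sum_ir_i^{d-1}\le C,
\]
such that, inside the $i$-th box, $E$ differs from $\{(y-y_i)\cdot\sn_i<0\}$ by volume at most $\ep^2r_i^d$. In this proof $C$ does not depend on $\ep$ or $M$, while the $O$ and $o$ terms may. Put $z_i=\lfloor Ly_i\rfloor$ and $\chi_i=\chi_{\sn_i}(\cdot-z_i)$.

Let $\delta_L\to0$. On $\cT_L\cap\{\varrho_L(\phi,\1_E)<\delta_L\}$ the skeleton $g$ has energy at most $ML^{d-1}$ and at most $ML^{d-1}/\log^2L$ components. By compactness, its rescaled version tends to $\1_E$ in $L^1$, uniformly on this event. We must sum \eqref{eq:rho} over such $g$.

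Average over the integers $s_i\in[(1-2\ep)r_iL,(1-\ep)r_iL]$. This gives boxes $Q_i=z_i+s_iQ(\sn_i)\cap\Z^d$ with two properties:
\begin{itemize}
\item the sum of $|g-\chi_i|$ over the inner boundary of $Q_i$ is at most $C\ep(r_iL)^{d-1}$;
\item only $O(L^{d-2})$ edges of $S(g)$ are within distance $2$ of $\partial Q_i$.
\end{itemize}
There are polynomially many choices of $(s_i)$, so we fix one. Let $g_i=g$ on $Q_i$ and $g_i=\chi_i$ elsewhere. Write $g_i=g_i'+\eta_i$, where $\eta_i$ collects the components of $S(g_i)$ which lie inside $\sE(Q_i)$. Then $g_i'$ is a translate of an element of $\cG_{s_i}(\sn_i)$. Let $\omega$ be the restriction of $\nabla g$ to the edges which are not contained in any $Q_i$.

By the first property, the $g_i$ have total energy at most $C\ep L^{d-1}$ on the edges leaving the $Q_i$. So \eqref{eq:W} gives
\[
\nu_{\sE(V_L)}(g\sqsubset\phi)\le e^{C\ep L^{d-1}}\,e^{-(\beta-1)\|\omega\|_1}\prod_iw(g_i')\,e^{-(\beta-1)\cH(\eta_i)} .
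\]
The data $\omega,g_i',\eta_i$ determine $g$. By the second property, cutting $S(g)$ along the boundaries of the boxes leaves $O(L^{d-1}/\log^2L)$ components. Every polymer of $\eta_i$ contains one of these pieces, unless it is a multiple of $\1_{Q_i}$. By \eqref{eq:entropy}, the sums over $\omega$ and the $\eta_i$ therefore contribute $e^{o(L^{d-1})}$. The sum over $g_i'$ is at most $\Xi_{s_i}(\sn_i)$. Use \eqref{eq:tau}, and let $\ep\to0$ and $M\to\infty$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:LD}(b)}\label{sub:lower}
First let $v=\sum_{j\le m}\1_{P_j}$, where the $P_j\Subset O$ are polyhedra, not necessarily nested, and facets of different $P_j$ lie in different hyperplanes. We claim that for every $\delta>0$
\begin{equation}\label{eq:poly}
\liminf L^{1-d}\log\mu_L\big(\varrho_L(\phi,v)<\delta,\ \phi\ge-h\big)\ge-\sum_j\cP(P_j)-\int_OU(v),
\end{equation}
and that the same holds with both the wall and the integral removed.

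\emph{The steps.} Fix $\ep>0$. For a facet with outer normal $\sn$, choose a large $s$ and a finite subfamily of $\cG_s(\sn)$ of total weight at least $\exp(-(\tau(\sn)+\ep)\alpha(\sn)s^{d-1})$. Along the dilated facet place boxes $z+Q_s$, with $z\in\Z^d$ within distance $1$ of it, whose bases form a grid with gaps of width $\lceil\sqrt s\rceil$. Discard the boxes within a large constant distance of another facet. In each box choose an element $g_z$ of the subfamily. On the $3$-neighbourhood of the box let $g$ be $g_z(\cdot-z)$ plus the value of $v$ just outside the facet. Elsewhere let $g_x=v(x/L)$.

These functions $g$ are bounded uniformly in $L$. On the edges which meet no box, $\nabla g$ does not depend on the choices, and its energy is at most $\ep L^{d-1}$ if the $s$ are large. Every component of $S(g)$ contains such an edge, by the definition of $\cG_s$. So the events $\{g\sqsubset\phi\}$ are disjoint. By \eqref{eq:rho} and \eqref{eq:W},
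\begin{equation}\label{eq:steps}
\sum_g\nu_{\sE(V_L)}(g\sqsubset\phi)\ge\exp\Big(-L^{d-1}\Big(\sum_j\cP(P_j)+C\ep\Big)\Big).
\end{equation}
Given $g\sqsubset\phi$, with probability $1-o(1)$ the field $\eta=\phi-g$ has only small polymers. In that case $\phi$ vanishes off $V_L$ and $G_L\to v$ in $L^1$. Lemma~\ref{lem:skeleton} with $M$ large now gives the claim without the wall.

\emph{The wall.} Let $\eta$ have law $\nu'_{\sE(V_L)\setminus\overline{S(g)}}$, and put $B_x=\{\eta_x<-h-g_x\}$. Let $\Gamma_x$ be the box of radius $\log^3L$ around $x$. Condition on the polymers which do not vanish off $\Gamma_x$. They determine the events $B_z$ with $z\notin\Gamma_x$, and they are far from $x$. The other polymers form a gas $\nu'_\sE$. By Lemma~\ref{lem:spikes}, the conditional probability of $B_x$ is at most a deterministic $t_x$, where $t_x\le C/L$ for all $x$, and $t_x=(1+o(1))U(v(x/L))/L$ for all but $o(L^d)$ sites.

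The lopsided local lemma \cite{ES} states that no $B_x$ occurs with probability at least $\prod_x(1-t_x')$, provided that $t_x\le t_x'\prod_{z\in\Gamma_x}(1-t_z')$ for all $x$. Since $|\Gamma_x|=o(L)$, we may take $t_x'=(1+o(1))t_x$. The probability is thus at least $\exp(-L^{d-1}(\int_OU(v)+o(1)))$. Together with \eqref{eq:steps} and Lemma~\ref{lem:skeleton}, this proves \eqref{eq:poly}.

\emph{Convexity.} With Lemma~\ref{lem:single} we get $\cI(\1_P)=\cP(P)$ for polyhedra $P\Subset O$. So $\cP$ is lower semicontinuous on polyhedra. Extend $\tau$ homogeneously, and replace part of a facet with normal direction $\sn_1+\sn_2$ by finer and finer ridges with normal directions $\sn_1$ and $\sn_2$. In the limit, $\tau(\sn_1+\sn_2)\le\tau(\sn_1)+\tau(\sn_2)$. Thus $\tau$ is a norm.

For general $v$, the sets $\{v\ge j\}$ can be approximated in volume and perimeter by polyhedra $P_j\Subset O$. Then $\cP$ converges too, by Reshetnyak's continuity theorem \cite{AFP}. Small translations put the facets in different hyperplanes. So \eqref{eq:poly} holds for $v$ with right side $-J(v)$. Take $\cB_L=\{\varrho_L(\phi,v)<\delta_L,\ \phi\ge-h\}$ with $\delta_L\to0$ slowly. \qed

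\subsection{Proof of Proposition~\ref{prop:LD}(a)}
By \eqref{eq:cover} it is enough to show that $\cI^+(u)\ge J(u)$. Let $\delta_L\to0$ slowly.

\emph{Separation of the levels.} Put $\cA_L=\{\varrho_L(\phi,u)<\delta_L\}$ and $\cB_L=\{\varrho_L(\psi,0)<\delta_L\}$, so that $\mu_L(\cB_L)\to1$. For $k\ge0$, apply \eqref{eq:AD} to $\cA_L$ and $\cB_L+k$, with boundary conditions $0$ and $k$:
\[
\mu_L(\cA_L)\,\mu_L(\cB_L)\le\mu_L\big(\cA_L\wedge(\cB_L+k)\big)\,\mu_L\big((\cA_L-k)\vee\cB_L\big).
\]
By \eqref{eq:minmax} and \eqref{eq:cover}, $\cI(u)\ge\cI(u\wedge k)+\cI((u-k)_+)$. Use this once with $k=0$ and then repeatedly with $k=1$. Lemma~\ref{lem:single} gives
\begin{equation}\label{eq:levels}
\cI(u)\ge\sum_{j\ge1}\cP(\{u\ge j\};O).
\end{equation}

\emph{The cost of the wall.} Fix $N$, and let $\phi\in\cA_L$ with $\phi\ge-h$. The set $X=\{x\in V_L:\phi_x=-N\}$ has $(m_N+o(1))L^d$ sites, where $m_N=\int_O\mu(\phi_0=-N-u(y))\,dy$. Choose $A\subset X$ with $|A|\le L^{d-1/2}$, and replace the heights on $A$ by arbitrary values below $-h$. The result determines $\phi$ and $A$. Summed over the new values, its weight is at least $t^{|A|}$ times that of $\phi$, where $t=\lambda^{N-h}/(\lambda-1)$. Since $t|X|=O(L^{d-1})$, the sum of $t^{|A|}$ over the allowed sets $A$ is at least $\frac12(1+t)^{|X|}$. The new configurations still have profile $u$. Therefore
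\[
\cI^+(u)\ge\cI(u)+\frac{b\lambda^Nm_N}{\lambda-1}.
\]
By Fatou's lemma, the lower limit of the last term as $N\to\infty$ is at least $\int_OU(u)\ge\int_OU(u_+)$. With \eqref{eq:levels} this completes the proof. \qed

\section{The boundary layer}\label{sec:layer}
In this section $d\ge3$. We call the direction of $t$ vertical, the other directions lateral, and $\{y\}\times\Z$ a column. The proof of Theorem~\ref{thm:layer} rests on two facts. Steps at distance $k$ from each other repel with a force at most $e^{-ck}$, and steps within distance $k$ repel with a force at least $e^{-Ck}$.

\subsection{Main estimates on staircases}
Let $B=[1,\ell]^{d-1}$. A \emph{staircase} is a function $\sigma(t)$ of the form $\sigma_0+\sum_{i\le n}\1\{t>t_i\}$, with integers $\sigma_0$ and $t_1<\dots<t_n$. With $V_N=B\times[-N,N]$, put
\[
\mu^\sigma=\lim_{N\to\infty}\mu^\sigma_{V_N},\qquad\cZ(\sigma)=\lim_{N\to\infty}Z^\sigma_{V_N}/Z^0_{V_N}.
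\]
These limits exist, see Subsection~\ref{sub:stair}. Let $\zeta$ be the value of $\cZ$ for a single step. Paths below are nearest neighbour paths in $B\times\Z$.

\begin{proposition}\label{prop:stair}
Every staircase with $n$ steps has $\cZ(\sigma)\le\zeta^n$. There is $C_1\ge1$ such that the following holds for large $\ell$, with $k=\lceil C_1\log\ell\rceil$. If $n\le\ell$ and $t_i=ik$, then $\cZ(\sigma)\ge\frac12\zeta^n$, and with $\mu^\sigma$-probability at least $1-1/\ell$:
\begin{enumerate}
\item $|\phi-\sigma|\le k$ on $B\times[0,\ell^2]$;
\item no path in $\{\phi>\sigma_0\}$ joins $B\times\{0\}$ to $B\times\{k\}$.
\end{enumerate}
\end{proposition}

The second estimate makes the midpoint inequality strict. Let $I=\{y\}\times\{s+1,\dots,s'-1\}$ be a nonempty segment, with ends $z=(y,s)$ and $z'=(y,s')$ in $\partial I$. For $\xi,\xi'\in\Z^{\partial I}$ put $f(\xi)=-\log Z_I^\xi$ and
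\[
D_I(\xi,\xi')=f(\xi)+f(\xi')-f\big(\lfloor\tfrac{\xi+\xi'}2\rfloor\big)-f\big(\lceil\tfrac{\xi+\xi'}2\rceil\big).
\]

\begin{lemma}\label{lem:gain}
Always $D_I\ge0$. If $(\xi-\xi')_{z'}-(\xi-\xi')_z\ge2$, then $D_I(\xi,\xi')\ge e^{-C(|I|+\|\xi'\|_1)}$.
\end{lemma}

\subsection{Proof of \eqref{eq:low}}
Let $\ell$ be large and $T=k^2+1$. We show that
\begin{equation}\label{eq:zero}
V\supset x+[-\ell,\ell]^{d-1}\times[-T,\ell+T]\quad\Longrightarrow\quad\pi_V(\phi_x=0)\le C\,\frac{\log\ell}{\ell}.
\end{equation}
Then \eqref{eq:low} follows from the first bound of Lemma~\ref{lem:zeros}, with $\ell=\lfloor\min(e^{c'\sqrt r},L/4)\rfloor$ and $c'$ small. If this $\ell$ is not large, \eqref{eq:low} is trivial.

Let $\mu^0$ be the measure in the cylinder $B\times\Z$ with zero boundary condition and no wall, and let $Q=B\times[1,\ell]$. By Lemma~\ref{lem:spikes}, $\mu^0(\phi\ge-k\text{ on }Q)\ge\frac12$. Adding $k\1_Q$ gives
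\[
\mu^0(\phi\ge0\text{ on }Q)\ge\tfrac12e^{-2d\beta k\ell^{d-1}}.
\]
List the $\ell^d$ sites of $Q$ in order of nonincreasing $t$, and write the left side as a product of conditional probabilities. For some site $z$, the probability that $\phi_z<0$, given that the earlier heights are nonnegative, is at most $Ck/\ell$. Let $A$ consist of $z$ and the earlier sites, and put $m=\mu^0(\cdot\mid\phi\ge0\text{ on }A)$. Comparing the values $0$ and $-1$ at $z$, we get
\begin{equation}\label{eq:mzero}
m(\phi_z=0)\le Ck/\ell .
\end{equation}
Shift vertically so that $z\in B\times\{T\}$. Then $A\subset B\times[T,T+\ell]$. Translate $V$ so that $x=z$. Then $V\supset B\times[0,\ell+2T]$.

Let $\sigma$ be the staircase of Proposition~\ref{prop:stair} with $\sigma_0=0$ and $n=k$. The measure $m$ is dominated by $\mu^\sigma(\cdot\mid\phi\ge0\text{ on }A)$. Since $\sigma=k$ on $A$, this conditioning has probability at least $\frac12$. So under $m$ a path in $\{\phi>0\}$ crosses from $t=0$ to $t=k$ with probability at most $2/\ell$. By reflection, the same holds for crossings from $t=\ell+2T$ to $t=\ell+2T-k$.

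Reveal the heights on $\{t\le0\}\cup\{t\ge\ell+2T\}$, the clusters of $\{\phi>0\}$ which meet this set, and the outer boundaries of these clusters. With probability at least $1-4/\ell$, the unrevealed part $V'\subset V$ of the cylinder contains $A$. The heights on $\partial V'$ are at most $0$. So the conditional law in $V'$ is dominated by $\pi_{V'}$, and hence by $\pi_V$. This gives $m(\phi_z=0)\ge(1-4/\ell)\pi_V(\phi_z=0)$, and \eqref{eq:mzero} implies \eqref{eq:zero}. \qed

\subsection{Proof of \eqref{eq:up}}
Let $A$ be a large constant, to be fixed in Step 2. It is enough to treat $r\ge r_0(A)$. Put
\[
\ell=\lceil e^{A\sqrt r}\rceil,\quad k=k(r)=\lceil C_1\log\ell\rceil,\quad n=\lceil\ell^{1/10}\rceil,\quad r'=\lceil\ell^{1/6}\rceil,\quad q=e^{-\sqrt r}.
\]
Let $\mathsf S(N,r)$ be the statement that $\pi_V(\phi_{(y,t)}>10k)\le q$ for all $V\subset\{t\ge1\}$ with $|V|\le N$, all $y$ and all $t\le r$. Since $k\le C\sqrt r$, we need $\mathsf S(N,r)$ for every $N$.

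It holds if $\log N\le\sqrt r$. Indeed, for a large box $Q$ the measure $\pi_V$ is dominated by $\mu^k_Q(\cdot\mid\phi\ge0\text{ on }V\cup\partial V)$. By Lemma~\ref{lem:spikes} the conditioning has probability at least $\frac12$, and $\mu_Q^k(\phi_x>10k)\le C\lambda^{-9k}$. We shall prove that
\begin{equation}\label{eq:induct}
\mathsf S(\ell^{d-1}N,r')\quad\Longrightarrow\quad\mathsf S(N,r).
\end{equation}
This suffices. Under iteration $r$ grows faster than exponentially, while $\log N$ increases by $O(\log r')$ at each stage, so we eventually reach $\log N\le\sqrt r$.

Assume $\mathsf S(\ell^{d-1}N,r')$, and suppose that $\mathsf S(N,r)$ fails for some $V$ and $x$. Translating $V$ laterally and towards larger $t$, we may take $x=(0,r)$. Let $\sigma$ be the staircase of Proposition~\ref{prop:stair} with $n$ steps and $\sigma_0=k$. Put $B'=B\cap(2\Z)^{d-1}$. Call the column of $y\in B'$ \emph{steep} if $\phi_{(y,r)}-\phi_{(y,0)}>8k$. Let $\cS$ be the event that at least $q|B'|/2$ columns are steep. We derive two incompatible bounds on $\mu^\sigma(\cS)$.

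\step{1} \emph{The event $\cS$ is not too unlikely.} Let $V^+=\bigcup_{y\in B}(V+(y,0))$. Let $\cA$ be the increasing event that $\phi_{(y,r)}>10k$ for at least $q|B'|/2$ points $y\in B'$. By monotonicity each of these inequalities has $\pi_{V^+}$-probability at least $q$. So $\pi_{V^+}(\cA)\ge q/2$.

Put $Q=B\times[1,nk]$. For large $r$ we have $r\le nk<r'$ and $10k(r')\le n$. By $\mathsf S(\ell^{d-1}N,r')$ and a union bound, $\phi\le n$ on $\partial Q$ with $\pi_{V^+}$-probability at least $1-q/4$. Hence $\pi_Q^\xi(\cA)\ge q/4$, where $\xi=0$ on $B\times\{0\}$ and $\xi=n$ on the rest of $\partial Q$.

By Proposition~\ref{prop:stair}, with $\mu^\sigma$-probability at least $\frac12$,
\[
\phi\ge0\text{ on }Q,\qquad0\le\phi\le2k\text{ on }B\times\{0\},\qquad\phi\ge n\text{ on }B\times\{nk+1\}.
\]
On this event $\cA$ implies $\cS$. Given this event and the heights off $Q$, the law in $Q$ is $\pi_Q^{\xi'}$. Here $\xi'\ge\xi$ on the two ends of $Q$, and $\xi'\ge0$ on its $O(nk\ell^{d-2})$ lateral boundary sites. Monotonicity and \eqref{eq:bc} give
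\begin{equation}\label{eq:steeplow}
\mu^\sigma(\cS)\ge\frac q8\,e^{-Cn^2k\ell^{d-2}}\ge\exp(-\ell^{d-3/2}).
\end{equation}

\step{2} \emph{The event $\cS$ is very unlikely.} Choose $0=s_0<\dots<s_m=r$ with $m\le\sqrt r$ and $2\le s_{i+1}-s_i\le2\sqrt r$. Consider the segments $I=\{y\}\times\{s_i+1,\dots,s_{i+1}-1\}$ with $y\in B'$. No two of them are adjacent.

Let $\psi$ have law $\mu^0$. For a polymer, $|\gamma_z|$ is at most its energy on a lateral ray from $z$, so $\sum_{z\in\partial I}|\gamma_z|\le2d\,\cH(\gamma)$. By \eqref{eq:peierls}, the mean of $\exp(\sum_{\partial I}|\psi_z|)$ is at most $e^{|\partial I|}$. Call a column \emph{tame} if $\sum_{\partial I}|\psi_z|\le C_2\sqrt r$ for all its segments. For a suitable $C_2=C_2(d)$, a column fails to be tame with probability at most $q/8$. So the event $\cT$ that at most $q|B'|/4$ columns are not tame has $\mu^0(\cT)\ge\frac12$.

Let $\phi\in\cS$ and $\psi\in\cT$. At least $q|B'|/4$ columns are both steep and tame. Along such a column, $\phi-\psi$ increases from $t=0$ to $t=r$ by at least $8k-2C_2\sqrt r$. This is at least $2m$ when $A$ is large. So the increase across one of the segments is at least $2$. Lemma~\ref{lem:gain} gives, with $C_3$ independent of $A$,
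\[
\sum_ID_I(\phi|_{\partial I},\psi|_{\partial I})\ge\frac{q|B'|}4\,e^{-C_3\sqrt r}\ge\ell^{d-5/4}.
\]
The last inequality holds once $A$ is large enough, and this fixes $A$.

In a long finite cylinder, sum out the heights in all the segments. The weight of the remaining heights is the product of the $Z_I^\phi$ and of the Boltzmann factors of the edges which meet no segment. The events $\cS$ and $\cT$ depend only on these remaining heights. Apply the midpoint case of Lemma~\ref{lem:four} to these weights, and let the length of the cylinder tend to infinity:
\[
\exp(\ell^{d-5/4})\,\cZ(\sigma)\,\mu^\sigma(\cS)\,\mu^0(\cT)\le\cZ(\lfloor\sigma/2\rfloor)\,\cZ(\lceil\sigma/2\rceil).
\]
The two staircases on the right have $n$ steps in total. By Proposition~\ref{prop:stair}, $\mu^\sigma(\cS)\le4\exp(-\ell^{d-5/4})$. This contradicts \eqref{eq:steeplow} and proves \eqref{eq:induct}. \qed

\subsection{Proof of Lemma~\ref{lem:gain}}
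The function $f$ is invariant under adding constants, and it is submodular by \eqref{eq:AD}. Write
\[
\delta_{A,A'}(\omega)=f(\omega+\1_A+\1_{A'})+f(\omega)-f(\omega+\1_A)-f(\omega+\1_{A'}).
\]
If $A,A'\subset\partial I$ are disjoint, then $\delta_{A,A'}\le0$. If $A\supset A'$, then $\delta_{A,A'}(\omega)=-\delta_{A^c,A'}(\omega-\1_{A^c})\ge0$.

Adding an even constant to $\xi$, assume $\xi\ge\xi'$, and put $A_i=\{\xi-\xi'\ge i\}$ for $i\ge1$. The two midpoints are $\xi'+\sum_{i\text{ even}}\1_{A_i}$ and $\xi'+\sum_{i\text{ odd}}\1_{A_i}$. So $D_I$ telescopes into a sum of terms $\delta_{A_i,A_j}$, one for each odd $i$ and even $j$. All of them are nonnegative. We may order the telescoping so that any one chosen term is evaluated at $\xi'$.

Under the assumption of the lemma there is $i$ with $z\notin A_i$ and $z'\in A_{i+1}$. Put $\omega=\xi'-\1_{A_i^c}$. Telescoping once more, over the points of $A_i^c$ and of $A_{i+1}$, we get
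\begin{equation}\label{eq:det}
D_I\ge-\delta_{A_i^c,A_{i+1}}(\omega)\ge-\delta_{\{z\},\{z'\}}(\omega)=\log\frac{K_{00}K_{11}}{K_{01}K_{10}},
\end{equation}
where $K_{ab}$ is the partition function on $I$ with boundary condition $\omega+a\1_z+b\1_{z'}$.

The segment is a chain with kernel $e^{-\beta|a-b|}$ and with positive site weights coming from the lateral neighbours. In particular $K_{ab}\le2^{|I|}$. By the Cauchy--Binet formula, $K_{00}K_{11}-K_{01}K_{10}$ is a sum over pairs of sequences $a_t<a_t'$, $s\le t\le s'$. These start at $(\omega_z,\omega_z+1)$ and end at $(\omega_{z'},\omega_{z'}+1)$. Each term is the product of the site weights and of the $2\times2$ minors of the kernel along the edges. For $a<a'$ and $b<b'$ the minor is nonnegative. If $\max(a,b)<\min(a',b')$, it is at least $(1-e^{-2\beta})e^{-\beta(|a-b|+|a'-b'|)}$.

Keep a single term. With $M=|\omega_z|+|\omega_{z'}|$, take $(a_t,a_t')=(-M,M+1)$ at the first and last sites of $I$, and $(0,1)$ at its other sites. This term is at least $e^{-C(|I|+\|\omega\|_1)}$. Since $\|\omega\|_1\le\|\xi'\|_1+|\partial I|$, the claim follows from \eqref{eq:det}. \qed

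\subsection{Proof of Proposition~\ref{prop:stair}}\label{sub:stair}
Let $\sE=\sE(B\times\Z)$. Remove from a configuration all the finite components of $S(\phi)$. What remains is an \emph{interface}. This is a function $G$ such that $G-\sigma$ has finite support in the cylinder and $S(G)$ has no finite component. As in \eqref{eq:rho},
\[
\cZ(\sigma)=\sum_Ge^{-\beta\cH_{B\times\Z}(G)-W_\sE(S(G))}.
\]
Under $\mu^\sigma$ the interface is sampled with these weights, and $\phi-G$ is then the polymer gas on $\sE\setminus\overline{S(G)}$. The passage to the limit $N\to\infty$ is justified by dominated convergence, since every component of $S(G)\cap\sE$ touches one of finitely many fixed edges. By \eqref{eq:AD} with $\xi'\equiv\sigma_0+1$, we have $\cZ(\sigma)\le\cZ(\sigma\wedge\xi')\cZ(\sigma\vee\xi')$. Induction gives $\cZ(\sigma)\le\zeta^n$.

\step{1} \emph{A single step is rigid.} Let $\sigma=\1\{t>0\}$. We claim that, outside an event of probability $C\ell^{d-1}e^{-cs}$,
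\begin{equation}\label{eq:rigid}
S(G)\subset\{|t|\le s\}\quad\text{and}\quad|G-\sigma|\le s .
\end{equation}
We follow \cite{Do}, after making the interaction positive as in \cite{DKS}. For connected $X\subset\sE$, let $n_X$ be the number of edges of $S(G)$ which touch $X$, and put $\Psi(X)=n_X|\Phi(X)|-\Phi(X)\1\{n_X>0\}\ge0$. Then
\[
e^{-W_\sE(S(G))}=e^{-\sum_{e\in S(G)}c_e}\sum_{\mathcal D}\prod_{X\in\mathcal D}\big(e^{\Psi(X)}-1\big),\qquad c_e=\sum_{X\subset\sE\text{ touching }e}|\Phi(X)| .
\]
Here $\mathcal D$ runs over finite families of connected sets which touch $S(G)$, called decorations. The numbers $c_e\ge0$ are invariant under vertical shifts, and $e^{\Psi(X)}-1\le e^{-\beta|X|/4}$. This defines a probability measure on pairs $(G,\mathcal D)$.

Call a column \emph{simple} if $G(y,\cdot)=\1\{t>j\}$ for some $j$. Call $y\in\Z^{d-1}$ \emph{flat} if the columns within distance $2$ of $y$ are simple, equal, and meet no decoration. A \emph{defect} (a wall in the terminology of \cite{Do}) is a component $Y$ of the set of non-flat points, for sup norm adjacency. Every lateral edge of $S(G)$, every non-simple column and every decoration lies over a single defect, together with all the edges touching it. Put
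\[
m(Y)=\sum_{e\text{ over }Y}|\nabla_eG|-|Y|+\sum_{X\in\mathcal D\text{ over }Y}|X| .
\]
A non-simple column has vertical energy at least $3$, so $|Y|\le C_0m(Y)$.

Define the position of the step by $j(y)=\sum_t(\sigma(t)-G(y,t))$. The gradient of $j$ lives on the edges inside defects, and its restriction to one defect is curl free. Since $d-1\ge2$, this restriction is the gradient of a function $j_Y$ which vanishes off $B$ and off the bounding box of $Y$. We have $j=\sum_Yj_Y$ and $|j_Y|\le\sum|\nabla j_Y|\le m(Y)$.

The \emph{shape} of a defect consists of $Y$ and of the columns and decorations over it, up to a common vertical shift. Since $S(G)$ has no finite component, each component of its part over $Y$ touches the step of a flat column next to $Y$. To specify a shape, choose $Y$, then $\nabla j_Y$, then $\nabla G$ over $Y$, and then the decorations. The second choice fixes the relative positions of the neighbouring flat steps, to which everything else is attached. So there are at most $C_0^m$ shapes with $m(Y)=m$ through a given point.

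Given shapes occur together with probability at most
\begin{equation}\label{eq:shapes}
\prod_ie^{-\beta m(Y_i)/4}.
\end{equation}
To see this, put $j_*=\sum_ij_{Y_i}$. Over each $Y_i$, erase the decorations and replace the columns by simple columns with step at $j-j_*$. Shift every other column and decoration vertically by $-j_*$. Each remaining defect moves rigidly, because $j_*$ is constant on it and on its neighbours. No lateral gradient is left on an edge which meets a column of some $Y_i$, and the boundary condition is preserved.

The result is again an interface. Indeed, a finite component would be a polymer which vanishes on all simple columns. It would then lie over one remaining defect, together with the edges touching it, and so it would have been present before the shift. The map is injective for given shapes, since they determine $j_*$. It multiplies the weight by at least the inverse of \eqref{eq:shapes}, as required.

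Let $M(y)$ be the sum of $m(Y)$ over the defects whose bounding box contains $y$. By \eqref{eq:shapes} and the count of shapes, the mean of $e^{M(y)}$ is at most $2$. In the column of $y$ we have $|G-\sigma|\le M(y)+1$, and the edges of $S(G)$ which meet it lie in $|t|\le C_0M(y)+1$. A union bound over $y\in B$ proves \eqref{eq:rigid}.

\step{2} \emph{Many steps.} For each $i\le n$ take an interface $G_i$ for the single step at $ik$, subject to the shifted condition \eqref{eq:rigid} with $s=k/4$. Then $G=\sigma_0+\sum_iG_i$ is an interface for $\sigma$, and it determines the $G_i$. By \eqref{eq:W}, its weight is the product of their weights, up to a factor $\exp(\pm Cnk\ell^{d-1}e^{-k/2})$. If $C_1$ is large, these interfaces therefore have total weight at least $(1-\ell^{-2})\zeta^n$. This is the lower bound on $\cZ(\sigma)$.

Since $\cZ(\sigma)\le\zeta^n$, these interfaces also carry probability at least $1-\ell^{-2}$. They satisfy $|G-\sigma|\le k/4$, and $G=\sigma_0$ on $\{t\le k/2\}$. Both (1) and (2) now follow from Lemma~\ref{lem:spikes} applied to $\phi-G$, and a union bound. \qed

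\subsection{Open questions}\label{sub:open}
\subsubsection{The top surfaces and the sharp constant}
We expect that the last $O(\log\log L)$ level surfaces are also at distance $O((\log L)^2)$ from a side, wherever their limit shapes touch it. Let $\mathsf m$ be the inverse correlation length of $\mu$. Balancing a repulsion $e^{-\mathsf m(X_j-X_{j-1})}$ against the pressure $\lambda^{-j}$ suggests $X_j\sim d\beta j^2/\mathsf m$. We have not proved either statement.

\subsubsection{Finer convergence}
Theorem~\ref{thm:shape} gives convergence in volume. Hausdorff convergence of the level surfaces remains open for $d\ge3$, and so does the choice between $E^-(p)$ and $E^+(p)$ at the exceptional pressures.

\subsubsection{All temperatures}
For $d\ge3$ the surface without a wall is localized at every temperature \cite{BFL}, and we expect both theorems to hold for all $\beta>0$. The inequality \eqref{eq:AD} and Lemma~\ref{lem:zeros} need no assumption on $\beta$. What is missing is a replacement for the polymer estimates.

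\end{document}
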